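\documentclass[a4paper,twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\an}{{\rm an}}
\newcommand{\sep}{{\rm sep}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmMAIN}{Theorem}
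\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{pro}[1][Proof]{\noindent{\it #1:} }{\hfill $\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Birational Galois sections over henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small {\bf Abstract} --- We determine the henselian fields over which all birational Galois sections come from rational valuations. They are the complete rank one fields of mixed characteristic $(0,p)$ whose $p$-cohomological dimension is at least $2$. The method also proves the case $p=2$ of Pop's metabelian theorem for varieties over $p$-adic fields.
\end{quotation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $K/k$ be a regular field extension, for example the function field of a geometrically integral variety. Restriction gives a surjection of absolute Galois groups
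\[
\Gal_K \to \Gal_k,
\]
whose continuous sections are called \textbf{birational Galois sections} of $K/k$. A $k$-valuation is a valuation, of any rank, that is trivial on $k$. It is \textbf{rational} if its residue field is $k$. We say that a section $s$ is \textbf{geometric} if there is exactly one $k$-valuation $\bar v$ of $K^\sep$ such that $\bar v|_K$ is rational and $s(\Gal_k)$ lies in the decomposition group $D_{\bar v}$.

For $k$ finite over $\bQ_p$, all sections are geometric. This is due to Koenigsmann \cite{Ko05} for curves and to Stix \cite{St13} in arbitrary dimension. Later work over these fields has reduced the amount of Galois theory that is needed. Pop showed that the $\bZ/p$ metabelian quotient suffices if $\mu_p\subset k$, first for curves \cite{Po10} and then for varieties under the assumption $p>2$, which he suggested might be removable \cite{Po17}. Str{\o}mmen \cite{Str15} treated solvable quotients, and Koenigsmann and Str{\o}mmen \cite{KS15} treated pro-$2$ quotients over $\bQ_2$. A proof of the section conjecture for proper hyperbolic curves over finite extensions of $\bQ_p$ has recently been announced \cite{OAa}; we do not use it.

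The proofs of Koenigsmann and Stix rest on the Galois characterization of $p$-adically closed fields, and those of Pop on the arithmetic of curves over local fields. In this note we allow any residue field and any value group, and find exactly how far the theorem of Stix extends. The answer, proved as Theorem \ref{thm:main}, is as follows.

\begin{thmMAIN}
Let $k$ be a field with a nontrivial henselian valuation, of any rank and in any characteristic. The following are equivalent.
\begin{enumerate}
\item[(a)] For every regular extension $K/k$, all birational Galois sections are geometric.
\item[(b)] All birational Galois sections of the rational function field $k(x)/k$ are geometric.
\item[(c)] For some prime $p$, the field $k$ is complete for a non-archimedean absolute value with $0<|p|<1$, and $\cd_p(\Gal_k)\geq 2$.
\end{enumerate}
\end{thmMAIN}

Thus (a) holds for higher local fields such as $\bQ_p\{\{t\}\}$, for the completion of any algebraic extension of $\bQ_p$ whose degree is not divisible by $p^\infty$, and for the Gauss completion of $\bC_p(t_1,t_2)$. It fails for perfectoid fields and for all fields of Laurent series, see Example \ref{ex:fields}. We also prove versions for the metabelian and the pro-$p$ quotient, Theorems \ref{thm:meta} and \ref{thm:pclosed}. For $k/\bQ_p$ finite, the first of these removes the assumption $p>2$ from \cite{Po17}. We obtain nothing over number fields.

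\smallskip

The first step follows Pop \cite{Po10}. A Brauer class of $k$ survives in the fixed field of a section, hence it survives at some valuation, here by a theorem of Mehmeti \cite{Me19}. The new step is Proposition \ref{prop:rigid}, which shows that such a valuation is a rational point. We convert the surviving class into a logarithmic derivation, using the familiar relation between symbols and differential forms \cite{BK86,Ku98}. The Steinberg relation in $k$ then forces every function to be close to a constant. In characteristic $p$, derivations are used to exploit Steinberg relations in \cite{OAb}. Finally we pass to higher dimension by elementary identities of the kind used in the theory of rigid elements \cite{AEJ87}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Review of symbols and of a local--global principle}\label{sec:review}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

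In Sections \ref{sec:review}--\ref{sec:higher}, a valued field $F$ is a field with a non-archimedean real absolute value. We write $\OO_F$, $\fm_F$, $\kappa_F$ for its valuation ring, maximal ideal and residue field. In these sections we assume that
\begin{equation}\label{eq:standing}
k \text{ is a complete valued field}, \qquad 0<|p|<1, \qquad \mu_p\subset k, \qquad \Br(k)[p]\neq 0 .
\end{equation}

Fix a primitive $p$th root of unity. For a field $F\supseteq k$, let $(a,b)_F\in\Br(F)[p]$ be the class of the symbol algebra of $a,b\in F^\times$. The symbol is bimultiplicative and antisymmetric, it vanishes if and only if $b$ is a norm from $F(\sqrt[p]{a})$, and $(a,1-a)_F=(a,-a)_F=0$. For $x,y\neq 0,1$ with $x(1-y)\neq 1$, expanding $\big(1-x(1-y),\,x(1-y)\big)_F=0$ gives
\begin{equation}\label{eq:identity}
(1-x,\,1-y)_F=-\Big(1+\frac{xy}{1-x},\ x(1-y)\Big)_F .
\end{equation}
By Merkurjev--Suslin \cite{MS82}, the symbol induces an isomorphism $K_2(F)/p\cong\Br(F)[p]$. Hence the \textbf{radical}
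\[
R=\{a\in k^\times \ ;\ (a,b)_k=0 \text{ for all } b\in k^\times\}\ \supseteq\ k^{\times p}
\]
is a proper subgroup of $k^\times$. If $k/\bQ_p$ is finite, then $R=k^{\times p}$ by local class field theory. We call a class \textbf{wild} if it has the form $(u,c)_k$ with $u\in 1+\fm_k$ and $c\in k^\times$.

\begin{lem}\label{lem:wild}
For every $\beta\in k^\times\setminus R$ there is $c\in k^\times$ such that $(\beta,c)_k$ is nonzero and wild.
\end{lem}
\begin{pro}
This is clear if $\beta\in k^{\times p}(1+\fm_k)$. Otherwise, after multiplying by a $p$th power, either $|\beta|\notin|k^\times|^p$, or $\beta$ is a unit whose residue is not a $p$th power. In both cases the elements $\beta^{i/p}$, $0\leq i<p$, form an orthogonal basis of $k'=k(\beta^{1/p})$, and $\kappa_{k'}/\kappa_k$ is purely inseparable. In particular $|\Tr(z)|\leq|p|\,|z|$ for $z\in k'$.

Suppose that all elements of $1+\fm_k$ are norms from $k'$. Let $m\in k$ with $|p|\leq|m|<1$, and write $1+m=\Nm(1+y)$. Then $|y|<1$, because the norm induces the $p$th power map on residue fields. Expanding the product of the conjugates gives $m=\Nm(y)+\Tr(z)$ with $|z|<1$. Hence $m\in\Nm(y)(1+\fm_k)$, and $m$ is a norm. These elements $m$ generate $k^\times$, so $\beta\in R$, a contradiction. Thus $(\beta,c)_k\neq0$ for some $c\in 1+\fm_k$, and $(\beta,c)_k=(c,\beta^{-1})_k$ is wild.
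\end{pro}

We use the following case of the main theorem of Mehmeti \cite[Introduction and \S3]{Me19}. \emph{Let $C$ be a normal irreducible projective curve over $k$. Let $S$ be a smooth $k(C)$-variety with an action of a connected rational linear algebraic group $G$, such that $G(F)$ is transitive on $S(F)$ for every field $F\supseteq k(C)$ with $S(F)\neq\emptyset$. Then $S$ has a $k(C)$-point if it has a point over the completion of $k(C)$ at every nontrivial rank one valuation that extends the valuation of $k$ or is trivial on $k$.} This applies to the Severi--Brauer variety of a central simple algebra $A$, with $G=\GL_1(A)$.

Let $L$ be an algebraic extension of $k(x)$. Let $C$ run through the normal projective curves that belong to the finite subextensions of $L/k(x)$, and form the limit of their Berkovich spaces
\[
Y=\varprojlim C^{\an}.
\]
For $y=(y_C)\in Y$, the union $M_y$ of the completed residue fields $\cH(y_C)$ is a henselian valued extension of $k$. Evaluation at $y$ is a place $L\to M_y\cup\{\infty\}$.

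\begin{lem}\label{lem:LG}
If $a,b\in k^\times$ and $(a,b)_L\neq0$, then $(a,b)_{M_y}\neq0$ for some $y\in Y$.
\end{lem}
\begin{pro}
Let $Z_C$ be the set of $z\in C^\an$ with $(a,b)_{\cH(z)}\neq0$. Every completion in Mehmeti's theorem contains some $\cH(z)$ as a $k$-subfield. Hence $Z_C$ is nonempty.

The set $Z_C$ is closed. Indeed, if $z\notin Z_C$, then $b$ is a norm from $\cH(z)[T]/(T^p-a)$. The values of rational functions are dense in $\cH(z)$, so there is a norm $h$ from $k(C)[T]/(T^p-a)$ with $|h/b-1|<|p|^2$ at $z$. This inequality holds on a neighbourhood of $z$. At every point $z'$ of that neighbourhood $h/b$ is a $p$th power in $\cH(z')$, so that $z'\notin Z_C$.

The $Z_C$ thus form a projective system of nonempty compact spaces. Take $y$ in the limit.
\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From Brauer classes to logarithmic derivations}\label{sec:rigid}
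%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we consider extensions of valued fields $k\subseteq F\subseteq M$, with $M$ henselian, that satisfy two conditions.
\begin{enumerate}
\item[(A)] Some wild class of $k$ is nonzero in $\Br(M)$.
\item[(B)] For every $f\in F\setminus\{0,1\}$ there are $b,b'\in k^\times$ with
\[
f\in b\,M^{\times p},\qquad 1-f\in b'M^{\times p},\qquad (b,b')_k=0 .
\]
\end{enumerate}
Our aim is to show that $F=k$.

Let $A$ be a commutative $\OO_F$-algebra with $pA=0$. A \textbf{logarithmic derivation} of $F$ with values in $A$ is a homomorphism $\delta:F^\times\to(A,+)$ such that
\begin{equation}\label{eq:logder}
f\,\delta(f)+(1-f)\,\delta(1-f)=0 \qquad\text{for all } f\in\OO_F\setminus\{0,1\}.
\end{equation}
It kills $p$th powers. It also kills $-1$; for $p=2$ put $f=-1$ in \eqref{eq:logder}. We call $\delta$ \textbf{adapted} if it vanishes on $F^\times\cap M^{\times p}$.

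\begin{lem}\label{lem:det}
Let $\delta_1,\delta_2:k^\times\to A$ be logarithmic derivations of $k$. If $(b,b')_k=0$, then
\[
\delta_1(b)\,\delta_2(b')-\delta_1(b')\,\delta_2(b)=0 .
\]
\end{lem}
\begin{pro}
The left hand side is bimultiplicative and killed by $p$. By Merkurjev--Suslin it suffices to show that it vanishes for $b'=1-b$. If $|b|\leq1$, then $b$ or $1-b$ is a unit, and by \eqref{eq:logder} one of the vectors $(\delta_i(b))_i$ and $(\delta_i(1-b))_i$ is an $\OO_k$-multiple of the other. If $|b|>1$, then $1-b=-b(1-b^{-1})$ gives $\delta_i(1-b)=\frac{b}{b-1}\,\delta_i(b)$.
\end{pro}

Choose a spherically complete valued extension $E/F$ with $|E^\times|=\bR_{>0}$. For $|p|\leq\tau<1$ put
\[
A_\tau=\OO_E/\{z\ ;\ |z|\leq\tau\}.
\]
A nonzero element of $A_\tau$ has a well defined absolute value, and we put $|0|=0$. We need Ingleton's Hahn--Banach theorem \cite{In52} in the following form. \emph{Let $V$ be a vector space over a subfield of $E$, with an ultrametric seminorm, and let $z\in V$. Then there is a linear map $\ell:V\to E$ with $|\ell(w)|\leq\|w\|$ for all $w$ and $|\ell(z)|=\|z\|$.} The usual proof applies, since it only needs that pairwise intersecting balls in the target have a common point.

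Suppose that $F$ is discretely valued. Elements of $M$ close to $1$ are $p$th powers, so by (A) there is a largest $n\geq1$ with $(1+\fm_F^n,F^\times)_M\neq0$. We then call $g\in F^\times$ \textbf{visible} if $(1+\fm_F^n,g)_M\neq0$.

\begin{lem}\label{lem:exists}
There are $\tau$ and an adapted logarithmic derivation $\delta:F^\times\to A_\tau$ with $\sup|\delta(F^\times)|=1$. If $F$ is discretely valued and $g$ is visible, we can take $\delta$ with values in $\kappa_F\subset A_\tau$ and $\delta(g)=1$, where $\tau$ is the absolute value of a uniformizer.
\end{lem}
\begin{pro}
Let $\Lambda$ be the free $\OO_F$-module with basis $[h]$, $h\in F^\times$. Let $N\subseteq\Lambda$ be the submodule generated by
\[
[hh']-[h]-[h'],\qquad f[f]+(1-f)[1-f]\ \ (f\in\OO_F\setminus\{0,1\}),\qquad [h]\ \ (h\in F^\times\cap M^{\times p}).
\]
Then $p\Lambda\subseteq N$, and adapted logarithmic derivations are the same as $\OO_F$-linear maps on $\Lambda/N$. Put
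\[
r=\inf\{|m|\ ;\ m\in\fm_F,\ (1+m,F^\times)_M\neq0\}.
\]
We have $0<r<1$, by Hensel's lemma and (A). For $m\in F^\times$ with $|m|^2<r$ define
\[
\varphi_m:\Lambda\to\Br(M),\qquad \sum a_h[h]\mapsto\sum(1+ma_h,\,h)_M .
\]
This map is additive, because $(1+ma)(1+ma')\equiv1+m(a+a')$ modulo $m^2\OO_F$. It vanishes on $N$. This is clear for the multiples of the first and third kind of generators. For the second kind let $0\neq a\in\OO_F$ and $m'=ma$. The Steinberg relation gives $(1+m'f,f)_M=-(1+m'f,-m')_M$, and likewise for $1-f$. Hence, by the same congruence,
\[
(1+m'f,\,f)_M+(1+m'(1-f),\,1-f)_M=-(1+m',\,-m')_M=0 .
\]

Suppose first that $F$ is discretely valued, with uniformizer $\pi$. We may take $m=\pi^n$, and then $\varphi_m$ also kills $\pi\Lambda$. So a visible $g$ has nonzero class in the $\kappa_F$-vector space $\Lambda/(N+\pi\Lambda)$. A linear form with value $1$ on this class is the required $\delta$.

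Now suppose that $|F^\times|$ is dense. Choose $m_1,g$ with $(1+m_1,g)_M\neq0$ and $|m_1|^2<r$, and then $m$ with $|m_1|<|m|<\sqrt r$. For $t=m_1/m$ we have $|t|<1$ and $\varphi_m(t[g])\neq0$, so $t[g]\notin N$. On $\Lambda\otimes F$ consider the seminorm
\[
\|z\|=\inf\{|c|\ ;\ c\in F^\times,\ z\in cN\}.
\]
It is at most $1$ on $N$, at most $|p|^{-1}$ on $\Lambda$, and $\|[g]\|\geq|t|^{-1}$. Let $\ell$ be given by Ingleton's theorem for $z=[g]$, and choose $c\in E$ with $|c|=\sup_h|\ell([h])|$. Then $\tau=|c|^{-1}$ satisfies $|p|\leq\tau\leq|t|<1$, and $\delta(h)=\ell([h])/c\in A_\tau$ has the required properties.
\end{pro}

\begin{lem}\label{lem:approx}
Let $\delta:F^\times\to A_\tau$ be an adapted logarithmic derivation. Suppose that $|\delta(g)|^2>\tau$ for some unit $g\in\OO_F^\times$. Then there is $\varepsilon<1$ such that every element of $\OO_F$ has distance at most $\varepsilon$ from some element of $\OO_k$.
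\end{lem}
\begin{pro}
Put $\theta=|\delta(g)|$ and fix $\varepsilon$ with $\tau/\theta^2<\varepsilon<1$. The set $W=\OO_k+\{z\in F\ ;\ |z|\leq\varepsilon\}$ is a subring of $\OO_F$, and it contains the inverse of each of its elements of absolute value $1$. We claim that $W$ contains every nonzero $f\in\OO_F$ with $|\delta(f)|\geq\theta$. This suffices: for any nonzero $f\in\OO_F$ the claim applies to $f$ or to $fg$, and it applies to $g$.

If $|1-f|<1$, then $|\delta(1-f)|\geq\theta$ by \eqref{eq:logder}, and we replace $f$ by $1-f$. So we may assume that $1-f$ is a unit. Put $q=f/(f-1)\in\OO_F$, and let $z\in\OO_E$ lift $\delta(f)$. Take $b,b'$ as in (B). As $\delta$ is adapted, $z$ lifts $\delta(b)$ and $qz$ lifts $\delta(b')$.

Apply Ingleton's theorem to the $k$-vector space $E$ with the seminorm $\dist(-,kz)$. We get a $k$-linear map $\ell:E\to E$ that does not increase absolute values, with
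\[
\ell(z)=0,\qquad |\ell(qz)|=|z|\cdot\dist(q,k).
\]
It induces an $\OO_k$-linear endomorphism of $A_\tau$. So the restrictions of $\delta$ and $\ell\circ\delta$ to $k^\times$ are logarithmic derivations of $k$, and Lemma \ref{lem:det} says that $|z\,\ell(qz)|\leq\tau$. Thus $\dist(q,k)\leq\tau/\theta^2$, and $q\in W$. Since $q-1=1/(f-1)$ is a unit, $f=q/(q-1)$ lies in $W$.
\end{pro}

\begin{prop}\label{prop:rigid}
Conditions {\rm(A)} and {\rm(B)} imply $F=k$.
\end{prop}
\begin{pro}
As $k$ is complete, it suffices to show that $k$ is dense in $F$.

\smallskip

Assume first that $|F^\times|$ is dense in $\bR_{>0}$, and take $\delta$ from Lemma \ref{lem:exists}. Choose $h$ with $|\delta(h)|$ close to $1$. Multiplying by a $p$th power, we arrange that $|h|<1$ is also close to $1$. Then $g=1-h$ is a unit with $|\delta(g)|=|h|\,|\delta(h)|>\sqrt\tau$, so Lemma \ref{lem:approx} applies. It shows that $|F^\times|\cap(\varepsilon,1]\subseteq|k^\times|$, and hence $|F^\times|=|k^\times|$. After scaling, we see that for every $f\in F$ there is $a\in k$ with $|f-a|\leq\varepsilon|f|$. Iteration proves density.

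\smallskip

Assume now that $F$ is discretely valued, and let $e$ be the ramification index of $F/k$. We must show that $e=1$ and $\kappa_F=\kappa_k$. By (A) we have $n\geq e$. The invisible elements form a proper subgroup of $F^\times$, which contains $1+\fm_F$ by \eqref{eq:identity}. Uniformizers generate $F^\times$, so there is a visible uniformizer.

Let $f$ be any visible uniformizer, and take $b,b'$ as in (B). Lemma \ref{lem:exists} gives an adapted $\delta:F^\times\to\kappa_F$ with $\delta(b)=\delta(f)=1$, and $\delta(b')=\delta(1-f)=0$ by \eqref{eq:logder}. By Lemma \ref{lem:det}, every logarithmic derivation $k^\times\to\kappa_k$ kills $b'$. Among these are the valuation modulo $p$ and the maps $\pi_k^iu\mapsto D(\bar u)/\bar u$, where $\pi_k$ is a fixed uniformizer of $k$, $u$ is a unit, and $D$ is a derivation of $\kappa_k$. Therefore $b'\in k^{\times p}(1+\fm_k)$, and we may assume $b'\in1+\fm_k$. Define $f'\in\fm_F$ by $1-f'=(1-f)/b'$. Then
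\begin{equation}\label{eq:fprime}
1-f'\in M^{\times p},\qquad f'\equiv f+(b'-1)\pmod{\fm_F^2}.
\end{equation}

We claim that $f'$ is not a visible uniformizer if $n\geq2$. Indeed, if $f'$ is a uniformizer, apply \eqref{eq:identity} with $x=f'$ and $y\in\fm_F^{n-1}$. The left hand side is zero, and $1+xy/(1-x)$ runs through $1+\fm_F^n$. Since $1-y$ is invisible, we find that $f'$ is invisible.

If $e\geq2$, then $n\geq2$ and $f'\in f(1+\fm_F)$ is a visible uniformizer. This contradicts the claim, so $e=1$.

If some unit is visible, Lemmas \ref{lem:exists} and \ref{lem:approx} give $\kappa_F=\kappa_k$. Suppose that no unit is visible. Then all uniformizers are visible. Moreover $n\geq2$: if $n=1$, then $(1+\pi,F^\times)_M\neq0$ for some uniformizer $\pi$, although $1+\pi$ pairs trivially with $-\pi$ and with all units. The claim now shows that $f'\in\fm_F^2$. By \eqref{eq:fprime} every uniformizer $f$ of $F$ lies in $\fm_k+\fm_F^2$, and again $\kappa_F=\kappa_k$.
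\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From the projective line to higher dimensions}\label{sec:higher}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now consider fields $k\subseteq K\subseteq L$, with $k$ algebraically closed in $K$ and with no absolute value given on $K$ or $L$. We assume the following.
\begin{enumerate}
\item[(i)] $K^\times\subseteq k^\times L^{\times p}$.
\item[(ii)] For $a,b\in k^\times$, if $(a,b)_L=0$ then $(a,b)_k=0$.
\end{enumerate}
By (ii) we have $k^\times\cap L^{\times p}\subseteq R$. So there is a well defined homomorphism
\[
\rho:K^\times\to k^\times/R,\qquad \rho(f)=bR\quad\text{if } b\in k^\times \text{ and } f\in b\,L^{\times p}.
\]
It restricts to the projection on $k^\times$, and its kernel is $K^\times\cap RL^{\times p}$. The symbol of $k$ is a nondegenerate pairing on $k^\times/R$, and (ii) gives
\begin{equation}\label{eq:steinberg}
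\big(\rho(f),\rho(1-f)\big)_k=0\qquad\text{for all } f\in K\setminus\{0,1\}.
\end{equation}

\begin{prop}\label{prop:line}
For every $x\in K\setminus k$ there is a point $P\in\bP^1(k)$ such that $\rho(f)=f(P)R$ for all $f\in k(x)$ with $f(P)\neq0,\infty$.
\end{prop}
\begin{pro}
We may replace $K$ by $k(x)$, and $L$ by the algebraic closure of $k(x)$ in $L$. Let $Y$ be as in Lemma \ref{lem:LG}. Call $y\in Y$ active if some wild class of $k$ is nonzero in $\Br(M_y)$. Active points exist, by (ii) and Lemmas \ref{lem:wild} and \ref{lem:LG}.

Let $y$ be active, and let $F\subseteq M_y$ be the field of finite values $f(y)$, $f\in k(x)$. If $f=bu^p$ with $b\in k^\times$, $u\in L$ and $f(y)\neq0,\infty$, then $f(y)=b\,u(y)^p$. Together with \eqref{eq:steinberg}, this shows that $k\subseteq F\subseteq M_y$ satisfies (B). By Proposition \ref{prop:rigid} we have $F=k$. So $y$ lies above a point of $\bP^1(k)$.

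Suppose that two active points $y,y'$ lie above distinct points $P,P'$. Lemma \ref{lem:exists}, for $F=k$ and one field $E$, gives logarithmic derivations $\delta,\delta':k^\times\to A_\tau$ of supremum $1$ that are adapted to $M_y$ and $M_{y'}$ respectively. Here we have passed to the larger of the two values of $\tau$. Choose $a,a'\in k^\times$ with $\delta(a)\delta'(a')\neq0$. After multiplying $a$ and $a'$ by $p$th powers, we may assume that $1-a$ and $1-1/a'$ lie in $k^{\times p}$. Take $f\in k(x)$ with $f(P)=a$ and $f(P')=a'$, and let $b,b'\in k^\times$ satisfy $f\in bL^{\times p}$ and $1-f\in b'L^{\times p}$. Evaluating at $y$ and $y'$ gives
\[
\delta(b)=\delta(a),\qquad \delta(b')=\delta(1-a)=0,\qquad \delta'(b')=\delta'(1-a')=\delta'(a').
\]
As $(b,b')_k=0$, Lemma \ref{lem:det} yields $\delta(a)\delta'(a')=0$, a contradiction. Hence all active points lie above one point $P$.

Finally let $f(P)\neq0,\infty$ and $f\in bL^{\times p}$ with $b\in k^\times$. Then $\beta=f(P)/b$ is a $p$th power in $M_y$ for every active $y$. If $\beta\notin R$, Lemma \ref{lem:wild} gives a nonzero wild class $(\beta,c)_k$. By (ii) and Lemma \ref{lem:LG} it is nonzero over some $M_y$. This $y$ is active, which is absurd. So $\beta\in R$.
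\end{pro}

\begin{thm}\label{thm:core}
Assume \eqref{eq:standing}, {\rm(i)} and {\rm(ii)}. Then $K$ has a unique rational $k$-valuation $v$ whose maximal ideal satisfies $1+\fm_v\subseteq R\,L^{\times p}$.
\end{thm}
\begin{pro}
Put
\[
\fn=\{f\in K\ ;\ 1+af\in\ker(\rho)\text{ for all } a\in k\}.
\]
Clearly $k\fn=\fn$ and $\fn\cap k=\{0\}$. For $x$ and $P$ as in Proposition \ref{prop:line}, a function $f\in k(x)$ lies in $\fn$ if and only if $f(P)=0$. Indeed, the condition is sufficient by the proposition. If $f(P)\in k^\times$, then $\rho(1+af)=(1+af(P))R$ whenever $1+af(P)\neq0$. If $f(P)=\infty$, then $\rho(1+af)=a\rho(f)$ for $a\neq0$. In both cases $\rho(1+af)\neq1$ for some $a$, since $R\neq k^\times$. We deduce:
\begin{enumerate}
\item[(1)] every $f\in K$ lies in $k+\fn$ or has its inverse in $\fn$;
\item[(2)] if $f\in\fn$ is nonzero, then $f/(1+f)\in\fn$ and $1/f\notin\fn$.
\end{enumerate}

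Let $x,y\in\fn$ be nonzero. By (2) we have $xy\neq1$. For $a\in k^\times$ put
\[
z_a=\frac{ax\,(1-y/a)}{1-ax},\qquad\text{so that}\qquad 1+z_a=\frac{1-xy}{1-ax}.
\]
Then $\rho(z_a)=a\rho(x)$ and $\rho(1+z_a)=\rho(1-xy)$. By \eqref{eq:steinberg} the class $\rho(1-xy)$ is orthogonal to $-a\rho(x)$ for every $a\in k^\times$, so it is trivial. Replacing $x$ by its multiples, we find $xy\in\fn$.

Next, for $a\in k$ the identity
\[
1+ay(1+x)=(1+ay)\Big(1+x\cdot\frac{ay}{1+ay}\Big)
\]
shows that $(1+\fn)\fn\subseteq\fn$. Since $(1+ax)^{-1}\in1+\fn$ by (2), the identity
\[
1+a(x+y)=(1+ax)\Big(1+\frac{ay}{1+ax}\Big)
\]
then gives $x+y\in\fn$. Thus $k+\fn$ is a ring. By (1) it is a valuation ring of $K$, with maximal ideal $\fn$ and residue field $k$.

If $v$ is any valuation as in the theorem, then $\fm_v\subseteq\fn$, so $\OO_v=k+\fm_v\subseteq k+\fn$. An inclusion of valuation rings reverses the maximal ideals. Hence $\fm_v=\fn$.
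\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On sections over henselian fields}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We begin with the metabelian quotient. For a field $F\supset\mu_p$, let $F^{(1)}$ be its maximal elementary abelian $p$-extension, and put $F^{(2)}=(F^{(1)})^{(1)}$.

\begin{thm}\label{thm:meta}
Assume \eqref{eq:standing} and let $K/k$ be regular. Let $s_1$ be a section of $\Gal(K^{(1)}/K)\to\Gal(k^{(1)}/k)$ that lifts to a section $s_2$ of $\Gal(K^{(2)}/K)\to\Gal(k^{(2)}/k)$. Then there is a unique rational $k$-valuation $v$ of $K$ whose decomposition group contains
\[
s_1\big(\Gal(k^{(1)}/k(R^{1/p}))\big).
\]
If $k\supset\mu_p$ is a finite extension of $\bQ_p$, for any prime $p$, this group is the whole image of $s_1$.
\end{thm}
\begin{pro}
Let $L\subseteq K^{(1)}$ be the fixed field of the image $\Gamma$ of $s_1$. Since $\Gamma\cong\Gal(k^{(1)}/k)$, the Kummer character of any $f\in K^\times$ agrees on $\Gamma$ with that of some $b\in k^\times$. This is (i).

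For (ii) we argue as in \cite{Po10}. Let $\xi\in H^2(\Gamma,\bZ/p)$ be the cup product of the Kummer characters of $a,b\in k^\times$, and assume $(a,b)_L=0$. By the five term exact sequence, the inflation maps from $H^2(\Gamma,\bZ/p)$ to $\Gal_L$ and to $\Gal(K^{(2)}/L)$ have the same kernel, because
\[
H^1(\Gal_{K^{(1)}},\bZ/p)=H^1(\Gal(K^{(2)}/K^{(1)}),\bZ/p).
\]
So $\xi$ vanishes on $\Gal(K^{(2)}/L)$. This group contains the image of $s_2$. Hence $\xi$ vanishes on $\Gal(k^{(2)}/k)$, and $(a,b)_k=0$.

The decomposition field in $K^{(1)}$ of a $k$-valuation $v$ is $K((1+\fm_v)^{1/p})$, since the residue characteristic is $0$. The group in the statement has fixed field $L(R^{1/p})$. By Kummer theory the first field lies in the second if and only if $1+\fm_v\subseteq RL^{\times p}$. Now apply Theorem \ref{thm:core}.
\end{pro}

For larger quotients the radical disappears from the statement. The next theorem covers the absolute Galois group, its geometrically pro-$p$ quotient and, if $\mu_p\subset k$, its maximal pro-$p$ quotient.

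\begin{thm}\label{thm:pclosed}
Let $k$ be complete for a non-archimedean absolute value with $0<|p|<1$, and let $K/k$ be regular. Let $\tilde K/K$ be a Galois extension with $\mu_p\subset\tilde K$ and $\tilde K^\times=\tilde K^{\times p}$, and let $\tilde k$ be the algebraic closure of $k$ in $\tilde K$. Assume that $\tilde k/k$ has a finite subextension $k'$ with $\mu_p\subset k'$ and $\Br(k')[p]\neq0$. Then every section of
\[
\Gal(\tilde K/K)\to\Gal(\tilde k/k)
\]
has image in the decomposition group of a unique $k$-valuation $\tilde v$ of $\tilde K$ with $\tilde v|_K$ rational.
\end{thm}
\begin{pro}
Let $G$ be the image of the section and $L$ its fixed field, so that $\tilde K=L\otimes_k\tilde k$. Put $L'=Lk'$. Then $\Gal(\tilde K/L')\cong\Gal(\tilde k/k')$, and $k'$ is algebraically closed in $L'$. Neither $\tilde K$ nor $\tilde k$ has a cyclic extension of degree $p$. Hence Kummer theory gives $L'^\times=k'^\times L'^{\times p}$, and $H^2(\Gal(\tilde K/L'),\bZ/p)$ injects into $\Br(L')$. So the fields $k'\subseteq L'\subseteq L'$ satisfy (i) and (ii), and Theorem \ref{thm:core} provides a $k'$-valuation of $L'$ with residue field $k'$. Since $\tilde K=L'\otimes_{k'}\tilde k$, it has a unique extension $\tilde v$ to $\tilde K$, and the residue field of $\tilde v$ is $\tilde k$.

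We claim that $\tilde v$ is the only $k$-valuation of $\tilde K$ that has residue field algebraic over $k$ and is fixed by an open subgroup of $G$. Let $w$ be such a valuation. Choose a finite extension $k''/k'$ in $\tilde k$ such that $\Gal(\tilde K/L'')$ fixes $w$, where $L''=Lk''$. The field $k'$ contains $\bQ_p$, so it is not formally real, and it contains elements that are not $p$th powers. Hence its maximal pro-$p$ extension is infinite \cite{Be74}, and $k''^\times\neq k''^{\times p}$.

An element $u\in L''$ of $w$-residue $1$ has exactly one $p$th root of residue $1$ in $\tilde K$. This root is fixed by $\Gal(\tilde K/L'')$, so $u\in L''^{\times p}$. The same holds for $\tilde v$. Thus every $f\in\fm_w\cap L''$ satisfies $1+k''f\subseteq L''^{\times p}$. The residue field of $\tilde v|_{L''}$ is $k''$, so the $\tilde v$-residue of $f$ cannot be finite and nonzero. It cannot be infinite either, since then $1+af\in afL''^{\times p}$ for all $a\in k''^\times$. Therefore $\fm_w\cap L''\subseteq\fm_{\tilde v}$, that is, $w$ is a coarsening of $\tilde v$ on $L''$. An algebraic extension of $k$ has no nontrivial $k$-valuation, so $w$ and $\tilde v$ agree on $L''$. Being fixed by $\Gal(\tilde K/L'')$, they agree on $\tilde K$. This proves the claim.

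The claim applies to the $G$-conjugates of $\tilde v$, so $G$ fixes $\tilde v$. The residue field of $\tilde v|_L$ is then $\tilde k^G=k$, and $\tilde v|_K$ is rational. Uniqueness also follows from the claim.
\end{pro}

\begin{rmk}
The condition on the Brauer group is necessary already for pro-$p$ quotients. Suppose that $\mu_p\subset k$ and $\Br(k)[p]=0$, and let $c\in k^\times\setminus k^{\times p}$. The maximal pro-$p$ quotient of $\Gal_k$ is free, so every retraction $k(x)^\times/p\to k^\times/p$ comes from a section of the pro-$p$ quotients. Send $x$ to $c$ and all other monic irreducible polynomials to $1$. This retraction is not given by evaluation at a point of $\bP^1(k)$, as one sees from the functions $x/(x-1)$ and $x-a$.
\end{rmk}

We turn to the fields over which the conclusion fails. For real and $p$-adic algebraic numbers, the failure caused by incompleteness was found by Koenigsmann \cite{Ko05}.

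\begin{lem}\label{lem:fail}
Let $k$ be a field with a nontrivial henselian valuation $u$. In each of the following cases $k(x)/k$ has a birational Galois section that is not geometric.
\begin{enumerate}
\item[(1)] The residue characteristic of $u$ is $0$.
\item[(2)] The residue characteristic of $u$ is $p>0$, and $\cd_p(\Gal_k)\leq1$.
\item[(3)] The field $k$ has characteristic $0$, the valuation $u$ has rank one, and $k$ is not complete.
\end{enumerate}
\end{lem}
\begin{pro}
If $k$ is separably closed, the trivial section lies in all decomposition groups and uniqueness fails. Assume that $k$ is not separably closed, and put $K=k(x)$. In each case we construct a section $s$ with image in a decomposition group of an extension $w$ of $u$ to $K$, such that every value of $w$ on $K^\times$ is smaller than some value of $u$.

Such a section is not geometric. Otherwise its fixed field $L$ is henselian both for an extension of $w$ and for a $k$-valuation $v$ whose residue field is purely inseparable over $k$. That residue field is not separably closed, so $v$ and $w$ are comparable on $L$ by \cite[Theorem 4.4.2]{EP05}. As $w$ is nontrivial on $k$, we must have $\fm_v\subseteq\fm_w$. A nonzero $f\in\fm_v\cap K$ then satisfies $w(cf)>0$ for all $c\in k^\times$, against the choice of $w$.

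In case (3) choose $x$ in the completion $\hat k$ but not in $k$. It is transcendental over $k$, and $\Gal_{\hat k}\cong\Gal_k$, since $k$ is henselian of characteristic $0$. The map $\Gal_{\hat k}\to\Gal_K$ gives $s$, and $w$ is the valuation induced by $\hat k$.

In cases (1) and (2), let $K_0$ be obtained from $K$ by adjoining compatible roots $x^{1/n}$ for all $n$ invertible in the residue field of $u$. Extend $u$ to $K_0$ by
\[
w\Big(\sum a_ix^i\Big)=\min_i\,\big(u(a_i),\,i\big)\ \in\ u(k^\times)\times\bQ,
\]
with the lexicographic order. Monomials with different exponents have different values, so the same formula describes the only extension of $w$ to $K_0k^\sep$. Hence a decomposition group $D\subseteq\Gal_{K_0}$ of $w$ maps onto $\Gal_k$. The residue field of $K_0k^\sep$ is separably closed, and its value group is divisible by all $n$ as above. So the kernel of $D\to\Gal_k$ is trivial in case (1) and a pro-$p$ group in case (2). In the second case the map splits because $\cd_p(\Gal_k)\leq1$, see \cite[I \S3.4, Proposition 16]{Se97}. Any splitting is a section $s$ as required.
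\end{pro}

The classification now follows.

\begin{thm}\label{thm:main}
For a field $k$ with a nontrivial henselian valuation the following are equivalent.
\begin{enumerate}
\item[(a)] For every regular extension $K/k$, all birational Galois sections are geometric.
\item[(b)] All birational Galois sections of $k(x)/k$ are geometric.
\item[(c)] For some prime $p$, the field $k$ is complete for a non-archimedean absolute value with $0<|p|<1$, and $\cd_p(\Gal_k)\geq2$.
\end{enumerate}
\end{thm}
\begin{pro}
Assume (c). A $p$-Sylow subgroup of $\Gal_k$ has a nonzero class in $H^2(-,\bZ/p)$, and its fixed field contains $\mu_p$. This class comes from a finite extension $k'/k$ with $\mu_p\subset k'$, so that $\Br(k')[p]\neq0$. Theorem \ref{thm:pclosed} for $\tilde K=K^\sep$ gives (a), and (a) trivially implies (b).

Assume (b), and let $u$ be a nontrivial henselian valuation of $k$. By Lemma \ref{lem:fail}(1) and (2), its residue characteristic is a prime $p$ with $\cd_p(\Gal_k)\geq2$. In particular $k$ has characteristic $0$, since $\cd_p\leq1$ in characteristic $p$. Coarsenings of $u$ are henselian. The coarsening $\OO_u[1/p]$ has residue characteristic $0$, so it is trivial by Lemma \ref{lem:fail}(1). Thus every nonzero prime ideal of $\OO_u$ contains $p$. The localization of $\OO_u$ at the radical of $(p)$ is therefore a henselian valuation ring of rank one with $0<|p|<1$. By Lemma \ref{lem:fail}(3), the field $k$ is complete for it.
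\end{pro}

\begin{ex}\label{ex:fields}
(1) Let $k$ be a complete discretely valued field of mixed characteristic $(0,p)$ with residue field $\kappa$. Then (c) holds if and only if $\kappa$ is imperfect or $p$ divides the order of $\Gal_\kappa$. Indeed, in these cases some finite extension $k'\supset\mu_p$ of $k$ has a cyclic extension of degree $p$ and ramification index $1$, from which a uniformizer is not a norm. In the remaining case Witt's decomposition $\Br(k')=\Br(\kappa_{k'})\oplus H^1(\kappa_{k'},\bQ/\bZ)$ shows that $\Br(k')[p]=0$ for all finite $k'/k$. In particular (c) holds for finite extensions of $\bQ_p$, which is the theorem of \cite{St13}, and for $\bQ_p\{\{t_1\}\}\cdots\{\{t_d\}\}$.

(2) The completion of an algebraic extension $k_0/\bQ_p$ satisfies (c) if and only if $p^\infty$ does not divide $[k_0:\bQ_p]$. This holds because restriction between local fields multiplies the invariant of a Brauer class by the degree.

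(3) The completion of $\bC_p(t_1,\dots,t_d)$ for the Gauss norm satisfies (c) if $d\geq2$. The residues of $t_1$ and $t_2$ are $p$-independent, so $(t_1,t_2)\neq0$.

(4) Perfectoid fields have $\cd_p\leq1$ by tilting \cite{Sch12}, so they admit non-geometric sections. By Lemma \ref{lem:fail} so does every field $\kappa((t))$, including $\bF_q((t))$ and $\bQ_p((t))$.
\end{ex}

\begin{rmk}
Let $k$ satisfy (c). Then a geometrically integral variety $X/k$ has a birational Galois section if and only if it has a smooth $k$-rational point. A rational valuation has a $k$-rational center on a smooth proper model of $k(X)$, and the implicit function theorem then makes the rational points of that model Zariski dense. Conversely, a smooth rational point gives a section by the construction with a system of parameters in \cite{St13}.
\end{rmk}

\end{document}
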